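\documentclass[10pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}

\newcommand{\p}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\tors}{\mathrm{tors}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\CH}{CH}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{const}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[]{Acyclic elliptic surfaces without points over $\mathbb{C}((t))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre asked whether a smooth projective variety $X$ over the function field of a
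complex curve has a rational point as soon as $H^i(X,\sO_X)=0$ for all $i>0$.
Enriques surfaces give counterexamples, even over $\C((t))$. We answer the question
over $\C((t))$ for all the remaining families of surfaces which are not of general
type. An elliptic surface with $p_g=q=0$ has a point if the multiplicities of its
multiple fibres are distinct powers of one prime. For every other list of at least
two multiplicities, there is such a surface without points. In particular, the
answer is negative for simply connected surfaces having geometrically an integral
decomposition of the diagonal.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A smooth projective variety $X$ is called \emph{acyclic} if $H^i(X,\sO_X)=0$ for
all $i>0$. In characteristic zero, rationally connected varieties are acyclic. They
have rational points over the function field of a complex curve, see \cite{GHS03},
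and over the field $K=\C((t))$, see \cite[Thm.~7.5]{CT11}. Serre asked whether
acyclicity is enough to produce a point over a function field, see \cite{GS01} and
\cite{GHMS05}. In \cite{GHMS05}, a counterexample is obtained from a family of
Enriques surfaces, and Lafon \cite{Laf04} found an Enriques surface with no point
over $K$. More Enriques surfaces without points are given in \cite{Sta09} and
\cite{OS24}. On the positive side, an acyclic variety over $K$ has a zero-cycle of
degree one, see \cite{ELW15}, and over a finite field the triviality of $\CH_0$
does produce a point, see \cite{Esn03}. The condition $X(K)=\emptyset$ means that
the special fibre of a regular model has no reduced component. Such fibres are
constructed in \cite{Cam05} for curves, in \cite{BCJW26} for K3 surfaces, and in
\cite{Jav26} for Calabi--Yau hypersurfaces. None of these varieties is acyclic.

All the acyclic surfaces without $K$-points that we know of in the literature are
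Enriques surfaces. This leaves open the problem of deciding for which acyclic
surfaces Serre's question has a positive answer over $K$. In particular, one may
hope that it does for simply connected surfaces, or in the presence of an integral
decomposition of the diagonal. We solve this problem for the surfaces which are not
of general type (Theorem \ref{main-thm}), and we show that both hopes fail (Theorem
\ref{dol-thm}). Surfaces of general type are not treated here.

An acyclic surface which is not of general type is geometrically rational, or
Enriques, or properly elliptic. By an \emph{acyclic elliptic surface} over a field
$F$ we mean a smooth projective acyclic surface $X$ with a relatively minimal genus
one fibration $f:X\to\p^1_F$. No section is assumed. Its \emph{type} is the
unordered list $(m_1,\dots,m_r)$ of the multiplicities $m_i\geqslant 2$ of its
geometric multiple fibres. The surface is geometrically rational if $r\leqslant 1$,
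it is an Enriques surface if the type is $(2,2)$, and it has Kodaira dimension $1$
otherwise. Here is a typical example.

\begin{exmp}
\label{first-exa}
Consider the Hesse pencil $u(x^3+y^3+z^3)=3xyz$ over $\C(t)$, with origin
$(1:-1:0)$. The point $(0:1:-1)$ has order $3$ on the fibre over $c_1=t$. The point
$(t:t:1)$ has order $2$ on the fibre over $c_2=3t^2/(1+2t^3)$. The logarithmic
transformations attached to these two points give a surface of type $(2,3)$. When
$t$ tends to $0$, its two multiple fibres collide at the triangle $xyz=0$. We will
see that a suitable form of this surface over $\C(t)$ has no $K$-point.
\end{exmp}

To describe the general method, let $E$ be an elliptic curve over $K(u)$. A
\emph{semistable model} of $E$ is an equation $y^2=x^3+Ax+B$, where $A$ and $B$ are
binary forms of degrees $4$ and $6$ over $\C[[t]]$ whose reductions modulo $t$ have
no common zero in $\p^1(\C)$. The reduction of this equation is an elliptic curve
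$E_0$ over $\C(u)$ whose singular fibres are all multiplicative. The points of
$\p^1(\C)$ under these fibres will be called the \emph{cusps}.

\begin{const}
\label{main-const}
Start from a curve $E$ with a semistable model for which $0$ is a cusp.
\begin{enumerate}
\item[(i)] Choose a non-zero torsion point $Q\in E(K(u))$ whose reduction meets the
identity component over the cusp $0$, and over no other cusp.
\item[(ii)] Choose closed points $c_j$ of $\p^1_K$ which specialise to $0$ and have
smooth fibres, together with torsion points $P_j\in E_{c_j}(K(c_j))$.
\item[(iii)] Take an $E$-torsor over $K(u)$ with residue $P_j$ at each $c_j$, with
no other multiple fibre, and whose residue along $t=0$ is the reduction of $Q$ (see
\S\ref{sec-main} for its existence). Let $X$ be its relatively minimal model.
\end{enumerate}
\end{const}

The point $Q$ prevents the existence of $K$-points away from the cusp $0$. Near
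this cusp, the multiple fibres have to do the same job. Whether they can depends
only on their multiplicities.

\begin{thm}
\label{main-thm}
Let $m_1,\dots,m_r\geqslant 2$ be integers. The following are equivalent.
\begin{enumerate}
\item[(1)] Every acyclic elliptic surface of type $(m_1,\dots,m_r)$ over $K$ has a
$K$-point.
\item[(2)] Either $r\leqslant 1$, or $m_1,\dots,m_r$ are pairwise distinct powers
of the same prime.
\end{enumerate}
When \textup{(2)} fails, a surface without $K$-points is given by Construction
\ref{main-const}.
\end{thm}

Let $Y$ be any acyclic surface of Kodaira dimension $1$ over $K$. Its minimal model
and its Iitaka fibration are defined over $K$, and the base of the fibration is
$\p^1_K$ because $\mathrm{Br}(K)=0$. The existence of a $K$-point is a birational
invariant of smooth projective varieties. So Theorem \ref{main-thm}, together with
the known cases of rational and Enriques surfaces, settles the question over $K$ in
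Kodaira dimension at most $1$. Note that (2) contains infinitely many families of
surfaces which are not rationally connected, starting with the type $(2,4)$. The
existence of points on them comes from the next theorem, which says that the
collision seen in Example \ref{first-exa} is unavoidable.

\begin{thm}
\label{struct-thm}
Let $f:X\to\p^1_K$ be an acyclic elliptic surface with $X(K)=\emptyset$. Then, for
a suitable coordinate on $\p^1_K$, its Jacobian has a semistable model, and two of
the geometric multiple fibres of $f$ specialise to the same cusp. These two fibres
can be chosen so that either they are conjugate over $K$, or their multiplicities
$m,m'$ satisfy $\ell\mid m$ and $\ell'\mid m'$ for two distinct primes
$\ell,\ell'$.
\end{thm}

A \emph{Dolgachev surface} is an acyclic elliptic surface of type $(m_1,m_2)$ with
$m_1$ and $m_2$ coprime. These surfaces give the counterexamples announced above.

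\begin{thm}
\label{dol-thm}
For any coprime integers $m_1,m_2\geqslant 2$, there is a Dolgachev surface $X$ of
type $(m_1,m_2)$ over $K$ with $X(K)=\emptyset$. The surface $X_{\Kb}$ is simply
connected and its group $\CH_0$ is universally trivial. For the type $(2,3)$, one
can take $X$ to be defined over $\C(t)$.
\end{thm}

\section{Notation and outline of paper}
\label{sec-notation}

We write $K=\C((t))$, and $v$ for its valuation. All fields contain $\C$, and we
use $e^{2\pi i/n}$ to identify $\mu_n$ with $\Z/n\Z$. In particular
$\Gal(\Kb/K)=\widehat{\Z}$.

Let $F$ be a field and let $\Lambda$ be a finite Galois module over $F$. An element
$g\in F^*$ has a Kummer character $\kappa_g:\Gal(\overline F/F)\to\widehat\Z$. For
an invariant element $a\in\Lambda$, we denote by $[g,a]\in H^1(F,\Lambda)$ the
class of $\sigma\mapsto\kappa_g(\sigma)a$. Let $\omega$ be a discrete valuation of
$F$, trivial on $\C$, at which $\Lambda$ is unramified. Restriction to the inertia
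group defines the \emph{residue} $\partial_\omega\gamma$ of a class
$\gamma\in H^1(F,\Lambda)$. It is an element of $\Lambda$ which is invariant over
the residue field. We have $\partial_\omega[g,a]=\omega(g)a$. Residues are
functorial in $\Lambda$, and they are preserved by extensions of valued fields with
ramification index $1$.

Let $L$ be a complete discretely valued field with valuation $v_L$ and
algebraically closed residue field. An elliptic curve $E$ over $L$ with
multiplicative reduction is a Tate curve, so that
$E(\overline L)=\overline L^*/q^{\Z}$ for some $q$ with $v_L(q)>0$, see
\cite[Ch.~V]{Sil94}. We set
\[
\phi:E(\overline L)\longrightarrow\Q/\Z,\qquad x\longmapsto v_L(x)/v_L(q).
\]
This homomorphism is Galois invariant, and it depends on the uniformisation only
through a sign. Its kernel on $E[n]$ is $\mu_n$. A point of $E(L)$ is killed by
$\phi$ if and only if it meets the identity component of the N\'eron model.

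\begin{lemma}
\label{local}
Let $L$ be as above, let $E$ be an elliptic curve over $L$, and let
$\alpha\in H^1(L,E)$ be the image of a class $\beta\in H^1(L,E[n])$.
\begin{enumerate}
\item[(1)] If $E$ has good reduction, then $\partial$ induces an isomorphism from
$H^1(L,E)$ onto the torsion subgroup of the reduction. In particular $\alpha$ and
$\partial\beta$ have the same order.
\item[(2)] If $E$ has multiplicative reduction, then $\alpha$ and
$\partial(\phi_*\beta)$ have the same order.
\item[(3)] If $E$ has additive reduction, then $H^1(L,E)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is classical, see \cite[\S 5.4]{CD89}. We recall the first two cases. In (1),
the group $E(L)$ is divisible and $E[n]$ is constant. Hence
$H^1(L,E)[n]=H^1(L,E[n])=\mathrm{Hom}(\widehat\Z,E[n])$. In (2), the map
$v_L/v_L(q)$ sends the sequence $0\to\Z\to\overline L^*\to E(\overline L)\to 0$ to
the sequence $0\to\Z\to\Q\to\Q/\Z\to 0$. Both $\overline L^*$ and $\Q$ have trivial
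$H^1$ and $H^2$. Therefore $\phi_*:H^1(L,E)\to H^1(L,\Q/\Z)$ is an isomorphism.
\end{proof}

We will use the following results of the theory of Ogg and Shafarevich, see
\cite[\S\S 5.3--5.6]{CD89} or \cite[Ch.~I]{FM94}.

\begin{thm}
\label{ogg}
Let $k$ be an algebraically closed field of characteristic $0$.
\begin{enumerate}
\item[(1)] The Jacobian fibration of an acyclic elliptic surface over $k$ is a
rational surface.
\item[(2)] Let $E$ be an elliptic curve over $k(u)$ whose minimal model is a
rational surface, and let $k(u)_c$ be the completion at $c$. Then the localisation
map
\[
H^1(k(u),E)\longrightarrow\bigoplus_{c\in\p^1(k)}H^1(k(u)_c,E)
\]
is bijective. The relatively minimal model of a torsor is an acyclic elliptic
surface, and the multiplicity of its fibre over $c$ is the order of the local class
at $c$.
\end{enumerate}
\end{thm}

Relatively minimal models of genus one curves commute with extensions of the field
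of constants. If $X$ is smooth over $K$ and has a $K$-point, then $X(K)$ is Zariski
dense by the implicit function theorem. So we may discard finitely many fibres when
we look for $K$-points.

In \S\ref{sec-jac}, we study the Jacobian of a surface without points. In
\S\ref{sec-disc}, we decide which fibres have a $K$-point, one residue disc at a
time. Theorems \ref{struct-thm}, \ref{main-thm} and \ref{dol-thm} are then proved
in \S\ref{sec-struct}, \S\ref{sec-main} and \S\ref{sec-dol}.

\section{Reduction of the Jacobian}
\label{sec-jac}

This section shows that the absence of points forces the Jacobian to have a
semistable model.

\begin{prop}
\label{semistable}
Let $f:X\to\p^1_K$ be an acyclic elliptic surface with $X(K)=\emptyset$, and let
$E$ be the Jacobian of its generic fibre. Then $E$ has a semistable model for a
suitable coordinate on $\p^1_K$.
\end{prop}

\begin{proof}
By Theorem \ref{ogg}(1), $E$ has an equation $y^2=x^3+Ax+B$, where $A,B\in K[U,W]$
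are forms of degrees $4$ and $6$. This equation is minimal: there is no point of
$\p^1$ at which $A$ vanishes to order at least $4$ and $B$ to order at least $6$.

Every smooth fibre of $f$ over a $K$-point is a non-trivial torsor. By Lemma
\ref{local}(3), its Jacobian has good or multiplicative reduction. This means that
\begin{equation}
\label{integral}
\min\left\{\tfrac14\,v(A(U_0,W_0)),\ \tfrac16\,v(B(U_0,W_0))\right\}\in\Z
\end{equation}
for all but finitely many $(U_0:W_0)\in\p^1(K)$. We apply this to a general point
of $\p^1(\C)$ and we multiply $(A,B)$ by $(t^{4s},t^{6s})$ for a suitable $s\in\Z$.
We may then assume that $A$ and $B$ have coefficients in $\C[[t]]$, and that their
reductions $\overline A,\overline B$ are not both zero.

Suppose that $\overline A$ and $\overline B$ have a common zero. After a change of
coordinates over $\C$, it is $(1:0)$. For a general $w\in\C$, the number
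(\ref{integral}) at $(1,tw)$ is a positive integer. Hence the forms
\[
A'=t^{-4}A(U,tW),\qquad B'=t^{-6}B(U,tW)
\]
have coefficients in $\C[[t]]$. It follows that $\overline A=aW^4$ and
$\overline B=bW^6$, with $(a,b)\neq(0,0)$. The coefficient of $W^4$ is the same in
$A$ and $A'$, and the coefficient of $W^6$ is the same in $B$ and $B'$. So the
reductions of $A'$ and $B'$ do not both vanish at $(0:1)$. If they have a common
zero, it is of the form $(1:w_1)$. We then replace $W$ by $W+w_1U$ and repeat the
operation.

Assume that this process never stops, and put
$w_\infty=w_1t+w_2t^2+\cdots\in\C[[t]]$. For every $s\geqslant 1$, the polynomial
$A(1,w_\infty+t^sT)$ in $T$ is divisible by $t^{4s}$, and $B(1,w_\infty+t^sT)$ is
divisible by $t^{6s}$. Letting $s$ tend to infinity, we see that $A$ vanishes to
order at least $4$ at $(1:w_\infty)$, and $B$ to order at least $6$. This
contradicts minimality. Hence the process ends with a semistable model.
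\end{proof}

For a semistable model, the forms $\overline A^3$ and $\overline B^2$ are coprime.
So the $j$-invariant of $E_0$ has degree $12$, and in particular it is not
constant. For a cusp $z$, we denote by $\phi_z:E_0(\C(u))\to\Q/\Z$ the map $\phi$
attached to the completion of $\C(u)$ at $z$.

\begin{lemma}
\label{bad-cusp}
For every torsion point $\rho\in E_0(\C(u))$, there is a cusp $z$ with
$\phi_z(\rho)=0$.
\end{lemma}

\begin{proof}
Let $N$ be the order of $\rho$. The pair $(E_0,\rho)$ defines a morphism from
$\p^1_\C$ to the modular curve $X_1(N)$. It is not constant, so it is surjective.
Let $z$ be a preimage of the cusp of $X_1(N)$ given by the Tate curve with a
generator of $\mu_N$. Then $z$ is a cusp of $E_0$, and $\rho$ lies in $\mu_N$ over
the completion at $z$.
\end{proof}

\section{Torsors over a residue disc}
\label{sec-disc}

In this section, $f:X\to\p^1_K$ is an acyclic elliptic surface whose Jacobian $E$
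has a semistable model. We choose an integer $n$ and a class
$\beta\in H^1(K(u),E[n])$ which lifts the class of the generic fibre of $f$. The
curve $E$ has good reduction at the Gauss valuation $t$ of $K(u)$, and we put
\[
\rho=\partial_t\beta\in E_0(\C(u))[n].
\]
We fix a dense open set $V\subset\p^1_K$ over which $E$ and $f$ are smooth, such
that $\beta$ extends to $H^1(V,E[n])$ and $f^{-1}(V)$ is the corresponding torsor.
For a closed point $c$ of $\p^1_K$, let $m(c)\geqslant 1$ be the multiplicity of
the geometric fibres over $c$.

Let $z\in\p^1(\C)$. Put $w=u-z$, or $w=1/u$ if $z=\infty$, and let $R=\C[[t,w]]$.
The \emph{residue disc} $D_z$ is the set of closed points of $\p^1_K$ which
specialise to $z$. For $c\in D_z$, let $g_c\in\C[[t]][w]$ be the monic minimal
polynomial of $w(c)$. By Weierstrass division, $g_c$ is a prime element of $R$, and
$R_{(g_c)}$ has the same completion as the local ring of $\p^1_K$ at $c$. Let $g$
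be the product of $t$ and of the $g_c$ for $c\in D_z\setminus V$. There is a
natural morphism $\Spec R[1/g]\to V$. Each point $u_0\in V(K)\cap D_z$ factors
through it, by means of the homomorphism $R\to\C[[t]]$ sending $w$ to $w(u_0)$.

\begin{lemma}
\label{evaluate}
Let $\Lambda$ be a finite abelian group and let
$\gamma\in H^1(\Spec R[1/g],\Lambda)$. For $u_0\in V(K)\cap D_z$, the class
$\gamma(u_0)\in H^1(K,\Lambda)$ has residue
\[
\partial_t\gamma+\sum_{c\in D_z\setminus V}v(g_c(u_0))\,\partial_c\gamma .
\]
\end{lemma}

\begin{proof}
The ring $R$ is factorial and its units are $n$-th powers for every $n$. By Kummer
theory, $H^1(\Spec R[1/g],\Z/n\Z)$ is the free $\Z/n\Z$-module generated by the
prime factors of $g$. Hence
$\gamma=[t,\partial_t\gamma]+\sum_c[g_c,\partial_c\gamma]$, and we evaluate this at
$u_0$.
\end{proof}

\subsection{Discs with good reduction}

\begin{prop}
\label{good-disc}
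Assume that $z$ is not a cusp and that $m(c)=1$ for all $c\in D_z$. Let
$u_0\in V(K)\cap D_z$. Then the fibre $X_{u_0}$ has a $K$-point if and only if
$\rho=0$.
\end{prop}

\begin{proof}
The model of $E$ is an elliptic curve over $R$. Since $R$ is strictly henselian,
$E[n]$ is constant over $R$. By Theorem \ref{ogg}(2) and Lemma \ref{local}(1), we
have $\partial_c\beta=0$ for all $c\in D_z$. By Lemma \ref{evaluate}, the residue
of $\beta(u_0)$ is the element $\rho$ of this constant group. We conclude by Lemma
\ref{local}(1).
\end{proof}

\subsection{Discs around a cusp}

Assume now that $z$ is a cusp. Then $A$ and $B$ are units of $R$, and $1/j(E)$ lies
in the maximal ideal. Let $q=1/j+744/j^2+\cdots\in R$. The Tate curve with
parameter $q$ has an equation $y^2=x^3+A'x+B'$ with $A',B'\in R^*$, and it has the
same $j$-invariant as $E$. Thus $A=d^2A'$ and $B=d^3B'$, where $d=BA'/(AB')$. The
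unit $d$ is a square in $R$, so the two curves are isomorphic over $R$. By
\cite[\S 8.8]{KM85}, we obtain an exact sequence over $R[1/q]$,
\[
0\longrightarrow\mu_n\longrightarrow E[n]\overset{\phi}{\longrightarrow}
\tfrac1n\Z/\Z\longrightarrow 0 .
\]
Consider a homomorphism from $R$ to a complete discrete valuation ring with
algebraically closed residue field, which sends $q$ to a non-zero element of the
maximal ideal. It pulls $\phi$ back to the map $\phi$ of \S\ref{sec-notation}. Note
also that $q$ is a unit of $R[1/g]$.

\begin{prop}
\label{cusp-disc}
Let $z$ be a cusp. There are elements $a_c\in\Q/\Z$, for $c\in D_z$, with the
following properties.
\begin{enumerate}
\item[(1)] We have $m(c)\,a_c=0$. If the fibre $E_c$ is smooth, then
$a_c=\phi(\partial_c\beta)$.
\item[(2)] For $u_0\in V(K)\cap D_z$, the fibre $X_{u_0}$ has a $K$-point if and
only if
\begin{equation}
\label{invariant}
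\phi_z(\rho)+\sum_{c\in D_z,\ m(c)>1}v(g_c(u_0))\,a_c=0\quad\text{in }\Q/\Z .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Let $\gamma=\phi_*\beta\in H^1(\Spec R[1/g],\frac1n\Z/\Z)$ and let
$a_c=\partial_c\gamma$. If $E_c$ is smooth, then $a_c=\phi(\partial_c\beta)$ by
functoriality, and $\partial_c\beta$ has order $m(c)$ by Theorem \ref{ogg}(2) and
Lemma \ref{local}(1). If $E_c$ is singular, then $g_c$ divides $q$. We apply Lemma
\ref{local}(2) to the completion of $\Kb(u)$ at a point over $c$, and we find that
$a_c$ has order $m(c)$. This proves (1).

The prime $t$ does not divide $q$, and the reduction of the Tate curve modulo $t$
is $E_0$ over $\C[[w]]$. Hence $\partial_t\gamma=\phi_z(\rho)$. By Lemma
\ref{evaluate} and (1), the left hand side of (\ref{invariant}) is the residue of
$\phi_*\beta(u_0)$. Now (2) follows from Lemma \ref{local}(2), applied to $E_{u_0}$
over $K$.
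\end{proof}

\section{Proof of Theorem \ref{struct-thm}}
\label{sec-struct}

Let $f:X\to\p^1_K$ be an acyclic elliptic surface with $X(K)=\emptyset$. By
Proposition \ref{semistable}, we are in the situation of \S\ref{sec-disc}. By Lemma
\ref{bad-cusp}, there is a cusp $z$ with $\phi_z(\rho)=0$. Let $S$ be the set of
points $c\in D_z$ with $m(c)>1$. By Proposition \ref{cusp-disc},
\begin{equation}
\label{nonzero}
\sum_{c\in S}v(g_c(u_0))\,a_c\neq 0\qquad\text{for all }u_0\in V(K)\cap D_z .
\end{equation}
In particular $S$ is not empty. If a point of $S$ is not $K$-rational, then two
conjugate multiple fibres specialise to $z$, and we are done. So we assume that all
the points of $S$ are $K$-rational.

Suppose that there is $c\in S$ such that the group generated by $a_c$ contains
$a_{c'}$ for all $c'\in S$. Define $u_0$ by $w(u_0)=w(c)+t^s$. For all large $s$,
the point $u_0$ is in $V(K)\cap D_z$, we have $v(g_c(u_0))=s$, and
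$v(g_{c'}(u_0))$ is independent of $s$ for $c'\neq c$. The sum in (\ref{nonzero})
is then equal to $(s+s_0)a_c$ for a fixed integer $s_0$. It vanishes for a suitable
$s$, which is a contradiction.

Therefore the groups generated by the $a_c$ are not totally ordered by inclusion. A
finite subgroup of $\Q/\Z$ is determined by its order. So there are $c,c'\in S$
such that neither of the orders of $a_c$ and $a_{c'}$ divides the other. Some prime
$\ell$ occurs with a larger exponent in the first order, and another prime $\ell'$
occurs with a larger exponent in the second. By Proposition \ref{cusp-disc}(1), we
have $\ell\mid m(c)$ and $\ell'\mid m(c')$. This completes the proof. \qed

\section{Proof of Theorem \ref{main-thm}}
\label{sec-main}

Conjugate fibres have the same multiplicity. So Theorem \ref{struct-thm} shows that
(2) implies (1). For the converse we carry out Construction \ref{main-const}.

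\subsection{Torsors with prescribed residues}

\begin{lemma}
\label{descent}
Let $F$ be $K$ or $\C(t)$, and let $E$ be an elliptic curve over $F(u)$ whose
minimal model is geometrically rational. Put $M=E(\overline F(u))$ and assume that
$H^2(F,M)=0$. Let $c_1,\dots,c_s$ be distinct closed points of $\p^1_F$ with smooth
fibres, and let $P_j\in E_{c_j}(F(c_j))$ be torsion points. Then there are an
integer $n$ and a class $\beta\in H^1(F(u),E[n])$ such that
\begin{enumerate}
\item[(1)] every prime factor of $n$ divides the order of some $P_j$;
\item[(2)] $\partial_{c_j}\beta=P_j$ for all $j$;
\item[(3)] the image of $\beta$ in $H^1(\overline F(u),E)$ is locally trivial at
every point which does not lie over some $c_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{ogg}(2) and Lemma \ref{local}(1), there is a unique class
$\overline\alpha\in H^1(\overline F(u),E)$ whose residues at the points over $c_j$
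are the conjugates of $P_j$, and which is locally trivial elsewhere. These local
data are Galois invariant, since $F$ contains the roots of unity. By uniqueness,
$\overline\alpha$ is Galois invariant. The exact sequence
\[
H^1(F(u),E)\longrightarrow H^1(\overline F(u),E)^{\Gal(\overline F/F)}
\longrightarrow H^2(F,M)
\]
shows that $\overline\alpha$ comes from a class $\alpha\in H^1(F(u),E)$. This group
is torsion, and the order of $\overline\alpha$ is the least common multiple of the
orders of the $P_j$. So we may discard the primary components of $\alpha$ at the
other primes. We let $n$ be the order of the resulting class, and we lift it to
$H^1(F(u),E[n])$.
\end{proof}

A class $[t,T]$, with $T\in E(F(u))_\tors$, becomes trivial over $\overline F(u)$.
Adding it to $\beta$, after enlarging $n$, preserves (2) and (3). If $E$ has a
semistable model, this operation adds the reduction of $T$ to $\partial_t\beta$.

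\begin{prop}
\label{criterion}
Let $X$ be given by Construction \ref{main-const}. Assume that
\begin{equation}
\label{condition}
\sum_j v(g_{c_j}(u_0))\,\phi(P_j)\neq 0
\end{equation}
for all $u_0\in t\C[[t]]$ distinct from the $c_j$. Then $X(K)=\emptyset$.
\end{prop}

\begin{proof}
In the notation of \S\ref{sec-disc}, $\rho$ is the reduction of $Q$, so it is not
zero. Let $u_0\in V(K)$ and let $z$ be its specialisation. If $z$ is not a cusp,
then $X_{u_0}(K)=\emptyset$ by Proposition \ref{good-disc}. If $z$ is a cusp other
than $0$, the left hand side of (\ref{invariant}) is $\phi_z(\rho)\neq 0$. If
$z=0$, it is the sum in (\ref{condition}). In both cases $X_{u_0}(K)=\emptyset$ by
Proposition \ref{cusp-disc}. So $X(K)$ is not Zariski dense, and hence it is empty.
\end{proof}

\subsection{A family of Legendre curves}

Let $\delta=0$, or let $\delta=t^e$ with $e$ odd and positive. We consider the
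curve
\[
E:\quad y^2=x(x-1)(x-\lambda),\qquad\lambda=u^2-\delta .
\]
In homogeneous coordinates, the roots of the cubic are $0$, $W^2$ and
$U^2-\delta W^2$. Their reductions do not all agree at any point. Hence $E$ has a
semistable model, with reduction $E_0:y^2=x(x-1)(x-u^2)$. The cusps are
$0,1,-1,\infty$, and the fibres over them have types $I_4,I_2,I_2,I_4$.

Let $Q=(1,0)$. Its reduction passes through the node of the cubic over $1$, $-1$
and $\infty$, but not over $0$. So $Q$ satisfies (i) of Construction
\ref{main-const}. On the disc $D_0$, the formula
$j=256(\lambda^2-\lambda+1)^3/(\lambda^2(\lambda-1)^2)$ shows that the Tate
parameter is $\lambda^2$ times a unit.

\begin{lemma}
\label{legendre}
With this notation, the following hold.
\begin{enumerate}
\item[(1)] We have $H^2(K,M)=0$, where $M=E(\Kb(u))$.
\item[(2)] The group $E_0(\C(u))$ has no non-zero point of odd order.
\item[(3)] Let $c\in D_0$ with $\lambda(c)\neq 0$, and let $v_c$ be the normalised
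valuation of $K(c)$. Let $m\geqslant 2$, and let $d$ be a common divisor of $m$ and
$2v_c(\lambda(c))$. Then there is a point $P\in E_c(K(c))$ of order $m$ such that
$\phi(P)$ has order $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\delta=0$, the Shioda--Tate formula shows that $M$ is finite. If
$\delta=t^e$, there are four fibres of type $I_2$ and one of type $I_4$, so $M$ has
rank $1$. Consider
\[
P=\bigl(-\delta,\ u\sqrt{-\delta(1+\delta)}\bigr)\in M .
\]
This section is different from the $2$-torsion section $(\lambda,0)$, and meets it
on the smooth fibre over $u=0$. Hence $P$ has infinite order. Since $e$ is odd, a
topological generator $\sigma$ of $\Gal(\Kb/K)$ sends $P$ to $-P$. In both cases,
$\sigma-1$ is thus invertible on $M\otimes\Q$. We have $H^2(K,M_\tors)=0$, and
\[
H^2(K,M/M_\tors)=H^1(K,M\otimes\Q/\Z)=(M\otimes\Q/\Z)/(\sigma-1)=0 .
\]

(2) The component groups of $E_0$ are $2$-groups. So a non-zero point of odd order
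meets the identity component of every fibre. Its height is then at least $2$ by
\cite[Thm.~8.6]{Shi90}, whereas torsion points have height $0$.

(3) We have $E_c(K(c))=K(c)^*/q_c^{\Z}$, with $v_c(q_c)=2v_c(\lambda(c))$. So $q_c$
has a $d$-th root in $K(c)$. We take for $P$ the product of this root and of a
primitive $m$-th root of unity.
\end{proof}

\subsection{Choice of the multiple fibres}

Assume that condition (2) of Theorem \ref{main-thm} fails, so that $r\geqslant 2$.
After renumbering, we are in one of the following cases.
\begin{enumerate}
\item[(a)] $\ell_1=2$ divides $m_1$, and an odd prime $\ell_2$ divides $m_2$.
\item[(b)] All the $m_i$ are odd, and $\ell_1\mid m_1$, $\ell_2\mid m_2$ for two
distinct primes $\ell_1,\ell_2$.
\item[(c)] All the $m_i$ are powers of $\ell=2$, and $m_1=m_2$.
\item[(d)] All the $m_i$ are powers of an odd prime $\ell$, and $m_1=m_2$.
\end{enumerate}
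Indeed, if the $m_i$ are powers of one prime, then two of them are equal. Otherwise
let $\ell_1$ be the smallest prime dividing their product, say $\ell_1\mid m_1$. If
another prime divides some $m_i$ with $i\neq 1$, we are in case (a) or (b). If not,
then $\ell_1$ divides $m_2$ and another prime divides $m_1$, and we exchange the
two indices.

In cases (a) and (b), put $N=\ell_1\ell_2$. We choose $\delta$ and the positions of
the first two multiple fibres according to the table below.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c|c|c|c|}
\hline
\text{Case}&\delta&\text{Closed points}&v_c(\lambda(c))\\ \hline
\text{(a)}&0&c_1=t^{\ell_2},\quad c_2=t^{\ell_2}+t^{N-1}&N\\ \hline
\text{(b)}&t^N&c_1=0,\quad c_2=t^{N-1}&N\\ \hline
\text{(c)}&0&c_1:\ u^2=t&2\\ \hline
\text{(d)}&t^\ell&c_1:\ u^2=t^{\ell+2}&2\ell\\ \hline
\end{array}
\]
The torsion points are given by Lemma \ref{legendre}(3). In cases (a) and (b), we
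take $P_i$ of order $m_i$ with $\phi(P_i)$ of order $\ell_i$, for $i=1,2$. In cases
(c) and (d), the closed point $c_1$ has degree $2$ and accounts for two multiple
fibres. We take $P_1$ of order $m_1$ with $\phi(P_1)$ of order $\ell$. In all cases
we add distinct $K$-points $c_3,\dots,c_r$ of $D_0$ with smooth fibres, and points
$P_i$ of order $m_i$ with $\phi(P_i)=0$.

Let $\beta$ be given by Lemma \ref{descent}, which applies by Lemma
\ref{legendre}(1). Its residue $\rho=\partial_t\beta$ is the reduction of a torsion
point $T\in E(K(u))$. Indeed, in cases (a) and (c) the curve $E$ is the base change
of $E_0$, and we take $T=\rho$. In cases (b) and (d) the integer $n$ is odd, so
$\rho=0$ by Lemma \ref{legendre}(2). We replace $\beta$ by $\beta+[t,Q-T]$. This
achieves step (iii) of Construction \ref{main-const}. By Theorem \ref{ogg}(2), the
resulting surface $X$ is an acyclic elliptic surface of type $(m_1,\dots,m_r)$.

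It remains to check (\ref{condition}). Let $u_0\in t\C[[t]]$ be distinct from the
$c_j$.

\textit{Cases} (a) \textit{and} (b). Put $s_i=v(u_0-c_i)\geqslant 1$. The sum in
(\ref{condition}) vanishes only if $\ell_1\mid s_1$ and $\ell_2\mid s_2$. Recall
that $v(c_1-c_2)=N-1$. If $s_1=s_2$, this common value is at most $N-1$, so it is
not divisible by $N$. If $s_1\neq s_2$, the smaller one is $N-1$, which is prime to
$N$. So the sum is not zero.

\textit{Case} (c). We have $v(u_0^2-t)=1$, and the sum is $\phi(P_1)\neq 0$.

\textit{Case} (d). The number $v(u_0^2-t^{\ell+2})$ is either $\ell+2$, or a
positive even integer at most $\ell+1$. It is not divisible by $\ell$, so the sum
is not zero.

By Proposition \ref{criterion}, we have $X(K)=\emptyset$. This proves Theorem
\ref{main-thm}. \qed

\section{Proof of Theorem \ref{dol-thm}}
\label{sec-dol}

Two coprime integers $m_1,m_2\geqslant 2$ are not powers of the same prime. So the
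existence of $X$ follows from Theorem \ref{main-thm}. For the geometric properties,
we fix an isomorphism $\Kb\cong\C$. A complex Dolgachev surface is simply
connected, see \cite{Dol81}, and so its integral cohomology has no torsion. It
satisfies $\CH_0=\Z$ by \cite{BKL76}, since it has $p_g=q=0$ and is not of general
type. A smooth projective complex surface with these two properties has universally
trivial $\CH_0$, see \cite[Prop.~1.9]{ACP17}. Equivalently, it has an integral
decomposition of the diagonal.

We now treat Example \ref{first-exa}. Let $F=\C(t)$ and let $E$ be the Hesse curve
$u(x^3+y^3+z^3)=3xyz$, with origin $O=(1:-1:0)$. It is defined over $\C(u)$. Its
minimal model is rational, with four singular fibres of type $I_3$, over $u=0$ and
$u^3=1$. So its minimal Weierstrass equation is a semistable model. The group
$E(\overline F(u))$ is finite by the Shioda--Tate formula, and $F$ has
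cohomological dimension $1$. Hence Lemma \ref{descent} applies.

Let $Q=(1:-e^{2\pi i/3}:0)$. The line through $O$ and $Q$ is $z=0$. It is a side of
the triangle over $u=0$, and of no other singular fibre. So $Q$ satisfies (i) of
Construction \ref{main-const}. We take
\[
c_1=t,\quad P_1=(0:1:-1),\qquad c_2=\frac{3t^2}{1+2t^3},\quad P_2=(t:t:1).
\]
The point $P_1$ is a flex, so it has order $3$. The point $P_2$ is fixed by the
involution exchanging $x$ and $y$, which is multiplication by $-1$, so it has order
$2$. Modulo $t$, both fibres become the triangle $xyz=0$, and the identity
component of the N\'eron model maps to the side $z=0$. The reductions of $P_1$ and
$P_2$ are $(0:1:-1)$ and $(0:0:1)$, which are not on this side. Hence $\phi(P_1)$
has order $3$ and $\phi(P_2)$ has order $2$.

Let $\beta\in H^1(F(u),E[n])$ be given by Lemma \ref{descent}. Its residue
$\rho=\partial_t\beta$ is a torsion point of $E(\C(u))$, and we replace $\beta$ by
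$\beta+[t,Q-\rho]$. We obtain a Dolgachev surface $X$ of type $(2,3)$ over $\C(t)$,
whose base change to $K$ is given by Construction \ref{main-const}. Since
$v(c_1-c_2)=1$, one of $v(u_0-c_1)$ and $v(u_0-c_2)$ is equal to $1$ for every
$u_0\in t\C[[t]]$. The orders of $\phi(P_1)$ and $\phi(P_2)$ are coprime, so
(\ref{condition}) holds. By Proposition \ref{criterion}, we have $X(K)=\emptyset$.
\qed

\begin{exmp}
We finish by reading Theorem \ref{main-thm} in terms of degenerations. Consider a
regular projective model over $\C[[t]]$ of an acyclic elliptic surface. By
\cite{ELW15}, the multiplicities of the components of its special fibre have no
common factor.

If the type is $(2,4)$, $(3,9)$ or $(2,4,8)$, then one of these components is
always reduced.

If the type is $(2,2)$, $(2,3)$, $(3,3)$, $(2,6)$ or $(2,4,4)$, then there is a
model in which none of them is reduced. For the type $(2,2)$, this gives another
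proof of Lafon's theorem.
\end{exmp}

\end{document}
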